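\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,csquotes}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\D}{\mathbb D}
\newcommand{\bN}{\mathbf N}
\newcommand{\eps}{\varepsilon}
\newcommand{\CR}{\mathrm{CR}}
\newcommand{\QD}{\mathrm{QD}}
\newcommand{\QS}{\mathrm{QS}}
\newcommand{\GQD}{\mathrm{GQD}}
\newcommand{\LF}{\mathrm{LF}}
\newcommand{\CLE}{\mathrm{CLE}}
\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\Weld}{\mathrm{Weld}}
\newcommand{\Rbb}{R_{\mathrm{bb}}}

\begin{document}
\title{The three-point constant of the percolation backbone\\ via conformal welding}
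\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The backbone of a percolation cluster is made of its $2$-connected blocks. For critical site percolation on the triangular lattice, we compute the scaling limit of the normalized probability that three points lie in one block. The limit is an explicit constant, approximately $1.277$. It is the backbone analog of the Delfino--Viti constant, but it is not given by the imaginary DOZZ formula alone. We deduce it from an exact formula for the joint law of three conformal radii attached to a block of $\CLE_\kappa$, valid for all $\kappa\in(4,8)$. The same formula shows that three given points lie in three different faces of an open block with limiting probability $\frac13-\frac{\sqrt3}{4\pi}$. The proof uses the conformal welding of quantum disks to evaluate the configurations in which a cluster is pinched between the marked points.
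\end{abstract}

\section{Introduction}

Critical percolation on the triangular lattice has a conformally invariant scaling limit, described by the conformal loop ensemble $\CLE_6$ \cite{CN,She09}. In conformal field theory, a local observable of such a model has two basic universal numbers. One is its exponent, which fixes the shape of its two- and three-point functions. The other is its \emph{three-point constant}
\begin{equation}\label{eq-ratio}
\lim_{\delta\to0}\frac{P^\delta(z_1,z_2,z_3)}{\sqrt{P^\delta(z_1,z_2)P^\delta(z_2,z_3)P^\delta(z_1,z_3)}},
\end{equation}
where $P^\delta$ denotes its correlation functions at mesh size $\delta$.

One way to compute such numbers is to draw the model on a Liouville quantum gravity (LQG) surface and cut along its interfaces. Building on \cite{She16,DMS}, Ang, Holden and Sun \cite{AHS} showed that quantum disks of finite area can be conformally welded along SLE curves, and that the pieces are independent given their boundary lengths. They also described surfaces with pinch points as Poissonian chains of disks. These ideas led to the following theorem of Ang, Cai, Sun and Wu \cite{ACSWa}, which had been predicted by Delfino and Viti \cite{DV}.
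\begin{displayquote}
If $P^\delta$ is the probability that the points lie in one open cluster, then \eqref{eq-ratio} is $\sqrt2$ times a value of the imaginary DOZZ formula, approximately $1.022$.
\end{displayquote}

The \emph{backbone} is obtained by asking for two disjoint connections instead of one. A \emph{block} is a maximal $2$-connected subgraph of an open cluster, so two sites share a block when two disjoint open paths join them. The corresponding exponent $\xi\approx0.35667$ was found by Nolin, Qian, Sun and Zhuang \cite{NQSZ}. It is transcendental, and no conformal field theory for the backbone is known. To our knowledge, no exact value has been proved or predicted for its three-point constant. Our Theorem~\ref{thm-perc} determines it.
\begin{displayquote}
If $P^\delta$ is the probability that the points lie in one open block, then the limit \eqref{eq-ratio} exists. It is the modulus of the imaginary DOZZ formula at the exponent $\xi$, multiplied by an elementary function of $\xi$. Its value is approximately $1.277$.
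\end{displayquote}
This follows from Theorem~\ref{thm-cle}, which concerns $\CLE_\kappa$ for every $\kappa\in(4,8)$. That theorem gives the joint moments of the conformal radii of three holes of a block.

Several other correlation functions have been found since \cite{ACSWa}. They include three-point functions for Potts spin clusters \cite{CLWZ} and for critical loop models \cite{Ang26}, and correlation functions expressed through conformal blocks \cite{JSW,CJSW}. For monochromatic arms, the exact results that we know of concern crossings of a single annulus: the backbone exponent \cite{NQSZ}, the crossing probability \cite{SXZ}, and the exponents for more arms \cite{Cai}. Conformal covariance of certain backbone probabilities was proved in \cite{CF}.

\bigskip
\noindent{\bf Proof ideas.}
The computation for clusters in \cite{ACSWa} uses a description of the holes of a cluster by the jumps of a stable process. We do not have such a description for a block, so we compute the \emph{difference} between the two problems.

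Blocks and interfaces are the vertices of a tree, and three points have a median in this tree. If the points lie in three holes of an open cluster, then the median is either an open block or an interface which pinches the cluster between them. The second possibility involves just one loop. Cutting an LQG sphere along this loop gives two trees of quantum disks, in which the marked disks are linked by Poissonian chains. The welding identity turns its contribution into an explicit integral.

Subtracting these integrals from the cluster formula isolates the block, but the conformal radii are still those of the holes of the cluster. To pass to the holes of the block, we weld the same marked disk in two ways: along its own boundary, and along the whole interface. The two answers differ by an explicit factor, which vanishes at the backbone exponent.

\medskip
\noindent{\bf Paper outline.}
Section~\ref{sec-main} contains the definitions, the main results, and the known results that we use. Sections~\ref{sec-chain}--\ref{sec-conclusion} treat $\CLE_\kappa$, and Section~\ref{sec-perc} treats the lattice. Appendix~\ref{app} evaluates some integrals.

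\section{Definition of blocks and statement of the main results}\label{sec-main}

We fix notation in Section~\ref{sub-prelim} and state our theorems in Section~\ref{sub-results}. Sections~\ref{sub-cle} and~\ref{sub-lqg} list the inputs from the literature, and Section~\ref{sub-outline} explains how they are combined.

\subsection{Preliminaries}\label{sub-prelim}

Fix $\kappa\in(4,8)$ and consider a nested $\CLE_\kappa$ on the Riemann sphere. The connected components of the complement of a loop are its \emph{pockets}; they are Jordan domains. The winding number of the loop takes two values, which divide the pockets into two \emph{sides}. Color the clusters of the CLE alternately black and white, choosing between the two colorings by a fair coin. Each loop then has a black side and a white side.

Every other loop is contained in the closure of exactly one pocket of a given loop, and we say that it lies in this pocket. A loop \emph{splits} two points or loops if they lie in different pockets. It \emph{separates} them if they lie on different sides.

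\begin{definition}[Blocks and holes]\label{def-block}
A \emph{block} is a maximal set of loops, no two of which are split by a third loop. Each loop of a block has one pocket $\Omega$ in which all the other loops of the block lie. The complement of $\overline\Omega$ is called a \emph{hole} of the block. These pockets $\Omega$ all have the same color, which is the color of the block.
\end{definition}

Each pocket $\Omega$ of a loop $\eta$ arises from exactly one block, namely $\eta$ together with the loops in $\Omega$ that are not split from $\eta$. We call it the block of $\Omega$. For $\kappa=6$, Lemma~\ref{lem-conv} relates holes to the faces of lattice blocks.

Given distinct $z_1,z_2,z_3\in\mathbb C$, let $\Theta$ be the event that they lie in three different holes $H_1,H_2,H_3$ of a black block. This block is unique; see Lemma~\ref{lem-median}. Let $\rho_i=\CR(H_i,z_i)$, where $\CR$ is the conformal radius. By M\"obius invariance,
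\begin{equation}\label{eq-V}
\E\big[\rho_1^{\lambda_1}\rho_2^{\lambda_2}\rho_3^{\lambda_3};\Theta\big]
=V(\lambda_1,\lambda_2,\lambda_3)\prod_{i=1}^3|z_i-z_{i+1}|^{\lambda_i+\lambda_{i+1}-\lambda_{i+2}}
\end{equation}
for some function $V$, with indices taken modulo $3$.

We use the parameters
\[
p=\frac\kappa4\in(1,2),\qquad \gamma=\frac4{\sqrt\kappa},\qquad Q=\frac\gamma2+\frac2\gamma,\qquad \nu_0=p-1 .
\]
The variables $\nu,\alpha,\lambda$, with or without an index $i\in\{1,2,3\}$, are always related by
\begin{equation}\label{eq-param}
\alpha=Q-\frac\gamma2\nu,\qquad \lambda=\alpha\Big(Q-\frac\alpha2\Big)-2=\frac{\nu_0^2-\nu^2}{2p}.
\end{equation}
Thus $\nu=\nu_0$ corresponds to $\alpha=\gamma$ and $\lambda=0$. Let
\[
\beta(\nu)=\sin\frac{2\pi\nu}p-\nu\sin\frac{2\pi}p .
\]
This function is positive on $(0,p/2]$ and at $p$, strictly convex on $(p/2,p)$, and zero at $1$. Hence $\beta(\nu)/(\nu-1)$ has a unique zero $\nu_*$ in $(0,p)$. Set $\xi=(\nu_*^2-\nu_0^2)/(2p)$. This is the backbone exponent of \cite{NQSZ}.

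Write $l(x)=\Gamma(x)/\Gamma(1-x)$, and let $\Upsilon=\Upsilon_{\gamma/2}$ be Zamolodchikov's function. The function $x\mapsto\Upsilon(\frac Q2+\frac\gamma4x)$ is even and entire of order $2$. Its zeros, with multiplicity, are
\begin{equation}\label{eq-zeros}
x=\pm(p+1+2m+2pn),\qquad m,n\ge0 .
\end{equation}
With $\bar\alpha=\alpha_1+\alpha_2+\alpha_3$, the DOZZ formula is
\begin{equation}\label{eq-dozz}
C(\nu_1,\nu_2,\nu_3)=\Big(\pi\, l(\tfrac1p)(\tfrac\gamma2)^{2-\gamma^2/2}\Big)^{\frac{2Q-\bar\alpha}\gamma}
\frac{\Upsilon'(0)\Upsilon(\alpha_1)\Upsilon(\alpha_2)\Upsilon(\alpha_3)}{\prod_{\pm,\pm}\Upsilon\big(\frac Q2+\frac\gamma4(\nu_1\pm\nu_2\pm\nu_3)\big)} .
\end{equation}

\subsection{Main results}\label{sub-results}

Let
\[
\sigma(u)=\frac{\prod_{i=1}^3\sinh(\nu_iu)}{\sinh(u)\sinh(pu)},\qquad
I_0=\int_0^\infty\coth(u)\,\sigma(u)\,du,\qquad
I_j=\int_0^\infty\coth(\nu_ju)\,\sigma(u)\,du
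\]
for $j=1,2,3$. These integrals converge when $\sum_i|\mathrm{Re}\,\nu_i|<p+1$, and they extend meromorphically (Lemma~\ref{lem-F}). Define
\begin{align}
F(\nu_1,\nu_2,\nu_3)&=\frac{\pi\prod_{i=1}^3\sin(\pi\nu_i/p)}{p\sin(\pi/p)}+\sin\Big(\frac{2\pi}p\Big)I_0-\sum_{j=1}^3\sin\Big(\frac{2\pi\nu_j}p\Big)I_j,\label{eq-F}\\
L(\nu)&=\big(\pi\, l(\tfrac1p)\big)^{\nu/2}\,\frac{\Gamma(1-\nu/p)}{\Gamma(\nu)\,\beta(\nu)} .\nonumber
\end{align}

\begin{theorem}[Three holes of a block]\label{thm-cle}
Let $\kappa\in(4,8)$ and $\lambda_1,\lambda_2,\lambda_3>-\xi$. Then $V(\lambda_1,\lambda_2,\lambda_3)$ is finite and
\begin{equation}\label{eq-main}
V(\lambda_1,\lambda_2,\lambda_3)=\frac{p}{2\pi\sin^2(\pi/p)}\,\frac{C(\nu_0,\nu_0,\nu_0)}{C(\nu_1,\nu_2,\nu_3)}\,F(\nu_1,\nu_2,\nu_3)\prod_{i=1}^3\frac{L(\nu_i)}{L(\nu_0)} .
\end{equation}
Here $\nu_i=\sqrt{\nu_0^2-2p\lambda_i}$, and removable singularities on the right are filled in.
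\end{theorem}

\begin{corollary}\label{cor}
For $\kappa\in(4,8)$,
\begin{equation}\label{eq-theta}
\P[\Theta]=\frac{p\,\big(\pi\cot(\pi\nu_0)\beta(\nu_0)-\beta'(\nu_0)\big)}{4\pi\sin^2(\pi/p)} .
\end{equation}
If moreover $\nu_*\ne1$, then
\begin{equation}\label{eq-Rkappa}
\lim_{\lambda\downarrow-\xi}\frac{V(\lambda,\lambda,\lambda)^2}{V(\lambda,\lambda,0)^3}
=-\frac{16\pi\sin^2(\pi/p)}{p\,\beta'(\nu_*)^3}\,\frac{C(\nu_*,\nu_*,\nu_0)^3}{C(\nu_0,\nu_0,\nu_0)}\,\Big(\frac FC\Big)(\nu_*,\nu_*,\nu_*)^2 .
\end{equation}
\end{corollary}

Now consider critical site percolation on the triangular lattice of mesh $\delta$, with open sites colored black. Let $z_i^\delta$ be a site nearest to $z_i$. Let $P^\delta(z_1,z_2,z_3)$ be the probability that $z_1^\delta,z_2^\delta,z_3^\delta$ lie in one black block, and define $P^\delta(z_i,z_j)$ likewise. The \emph{holes} of a lattice block are its faces. Let $\hat z_i$ be the center of a lattice triangle adjacent to $z_i^\delta$, chosen by a translation invariant rule. Let $\Theta^\delta$ be the event that $\hat z_1,\hat z_2,\hat z_3$ lie in three different holes of a black block.

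For $\kappa=6$, the number $a=2\nu_*=\sqrt{12\xi+1}\approx2.2978255$ is the root in $(2,3)$ of
\begin{equation}\label{eq-a}
\sin\frac{2\pi a}3+\frac{\sqrt3}4a=0 .
\end{equation}
Set
\begin{align*}
g(x)&=\frac{(3x^2+5)\sin\frac{\pi x}2-16\sqrt3\,x\cos\frac{\pi x}6+32\sin\frac{\pi x}6}{\cos\frac{\pi x}2},\\
h(N)&=\frac{(N^2-9a^2)^2(N^2-a^2)^6(N^2-9)}{(N^2-(2a+1)^2)^3(N^2-(2a-1)^2)^3(N^2-1)^3}.
\end{align*}

\begin{theorem}[The backbone three-point constant]\label{thm-perc}
For all distinct $z_1,z_2,z_3\in\mathbb C$, the limit \eqref{eq-ratio} exists and equals
\begin{equation}\label{eq-Rbb}
\Rbb=\frac{\sqrt3\,\pi^{3/2}}{576}\cdot\frac{256\sin^3\frac{\pi a}3+g(3a)-3g(a)}{\big(\frac{2\pi}3\cos\frac{2\pi a}3+\frac{\sqrt3}4\big)^{3/2}}\prod_{m,n\ge0}|h(5+4m+6n)|^{1/2}.
\end{equation}
Moreover, $\lim_{\delta\to0}\P[\Theta^\delta]=\frac13-\frac{\sqrt3}{4\pi}$.
\end{theorem}

The product converges because $h(N)=1+O(N^{-4})$. Numerically, the second fraction in \eqref{eq-Rbb} is about $5.594/0.5149$ and the product is about $7.02$, so $\Rbb\approx1.277$.

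\begin{remark}[Relation to \cite{ACSWa}]
The infinite product in \eqref{eq-Rbb} is the modulus of the normalized imaginary DOZZ formula. Replacing $a$ by $3/2$ in this product and multiplying by $\sqrt2$ gives the Delfino--Viti constant. For clusters, the moments of the conformal radii equal $1/C$ times one factor for each point. The integrals in \eqref{eq-F} are the correction to this product form.
\end{remark}

\begin{remark}[Relation to \cite{NQSZ}]
The function $\beta$ first appeared in \cite{NQSZ}, where conformal welding is used to find the law of the conformal radius of a single hole. Our argument meets $\beta$ again in \eqref{eq-r}. The new part of Theorem~\ref{thm-cle} is the interaction between the three points.
\end{remark}

\begin{remark}
The probability \eqref{eq-theta} tends to $0$ as $\kappa\uparrow8$, when clusters become trees. It tends to $\frac12$ as $\kappa\downarrow4$, when clusters lose their cut points. We expect \eqref{eq-Rkappa} to be the square of the backbone constant of the corresponding FK model, but we prove a lattice statement only for $\kappa=6$.
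\end{remark}

\subsection{Conformal loop ensembles}\label{sub-cle}

For a loop $\eta$, let $r_i(\eta)$ be the conformal radius, seen from $z_i$, of the component of the complement of $\eta$ that contains $z_i$. Let $\eta_i$ be the outermost CLE loop separating $z_i$ from the other two points. We use four known facts.

\begin{itemize}
\item[(C1)] The ensemble is M\"obius invariant, and only finitely many loops have spherical diameter above any given positive number. Given a loop, one of its pockets, and the loops outside that pocket, the loops inside it form a nested $\CLE_\kappa$ in the pocket \cite{She09,IG4,GMQ}.

\item[(C2)] For $\CLE_\kappa$ in $\D$, take the outermost loop winding around $0$, and the pocket of this loop containing $0$. For $\nu\in(0,p/2)$, the $\lambda$th moment of its conformal radius is \cite{SSW}
\[
S(\nu)=-\frac{\cos(\pi/p)}{\cos(\pi\nu/p)} .
\]

\item[(C3)] The intensity measure of the loops is a multiple of the loop measure $\SLE^{\rm loop}_\kappa$. The intensity measure of the boundaries of the pockets containing a given point is a multiple of $\SLE^{\rm loop}_{16/\kappa}$ \cite[Theorems 1.1 and 1.2]{ACSWb}.

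\item[(C4)] Suppose $|z_i-z_j|=1$ for $i\ne j$. There is a function $f$ such that, for $\nu_i\in(0,p/2)$,
\[
\E\Big[\prod_{i=1}^3r_i(\eta_i)^{\lambda_i}\Big]=\frac{f(\nu_1)f(\nu_2)f(\nu_3)}{C(\nu_1,\nu_2,\nu_3)} .
\]
This is the conformal radius formula from which \cite[Theorem 1.5]{ACSWa} is deduced. We need only its product form.
\end{itemize}

\subsection{Quantum surfaces and conformal welding}\label{sub-lqg}

We use the standard $\gamma$-LQG surfaces as defined in \cite{AHS,ACSWb}. Let $\QS$ and $\QD$ be the infinite measures on unmarked quantum spheres and disks. We write $A$ for quantum area, $\ell$ for boundary length, and $\QD=\int_0^\infty\QD(\ell)\,d\ell$. Since $|\QD(\ell)|$ is proportional to $\ell^{-2-p}$, we may normalize $\QD$ so that
\[
\Pi(d\ell):=\ell\,|\QD(\ell)|\,d\ell=\frac{2^{p-1}}{\Gamma(-p)}\,\ell^{-1-p}\,d\ell .
\]

Let $Y$ be the spectrally positive $p$-stable process with L\'evy measure $\Pi$. Let $\bN$ be its excursion measure above its infimum, with $-\inf Y$ as local time. An excursion encodes a looptree with one circle for each jump. Fill each circle of length $\ell$ with an independent quantum disk of boundary length $\ell$, called a \emph{bead}. The resulting surface is a \emph{generalized quantum disk} \cite{MSW,AHSY}, and the duration $T$ of the excursion is its generalized boundary length. The unrooted measure is $\GQD=T^{-1}\bN=\int_0^\infty\GQD(T)\,dT$.

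Let $\LF_{\mathbb C}$ and $\LF_\D$ denote Liouville fields, with superscripts for insertions. Fix $\mu=\sin(\pi/p)$, and write $K_\nu$ for the modified Bessel function.

\begin{itemize}
\item[(Q1)] Marking three points on $\QS$ according to quantum area, and sending them to $z_1,z_2,z_3$, gives a multiple of $\LF_{\mathbb C}^{(\gamma,z_i)_i}$ \cite{ArHuSu,AHSint}. If $\alpha_i<Q$, $\bar\alpha>2Q$ and $|z_i-z_j|=1$ for $i\ne j$, then \cite{KRV}
\[
D:=\LF_{\mathbb C}^{(\alpha_i,z_i)_i}[e^{-\mu A}]=\tfrac12\mu^{(2Q-\bar\alpha)/\gamma}\,C(\nu_1,\nu_2,\nu_3).
\]

\item[(Q2)] For a quantum disk of boundary length $\ell$ and for $M>0$, we have \cite{AG,ARS}
\[
G_M(\ell):=\E[e^{-\mu M^2A}]=\frac2{\Gamma(p)}\Big(\frac{M\ell}2\Big)^pK_p(M\ell).
\]
Marking one point on $\QD$ according to area gives a multiple of $\LF_\D^{(\gamma,0)}$. Let $\mathcal M_\nu$ be the same multiple of $\LF_\D^{(\alpha,0)}$. For $\nu\in(0,1)$, the FZZ formula \cite{Remy,ARS} reads
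\[
\mathcal M_\nu[e^{-\mu A};d\ell]=c(\nu)K_\nu(\ell)\frac{d\ell}\ell,\qquad
c(\nu)=\mathrm{const}\cdot\big(\pi\mu\, l(\tfrac1p)\big)^{\nu/2}\frac{\Gamma(1-\nu/p)}{\Gamma(\nu)} .
\]

\item[(Q3)] With $\Weld$ denoting conformal welding with a uniform twist, we have \cite{AHSloop}, \cite[Section 3]{ACSWb}
\begin{align*}
\QS\otimes\SLE^{\rm loop}_{16/\kappa}&=\mathrm{const}\int_0^\infty\ell\,\Weld(\QD(\ell),\QD(\ell))\,d\ell,\\
\QS\otimes\SLE^{\rm loop}_{\kappa}&=\mathrm{const}\int_0^\infty T\,\Weld(\GQD(T),\GQD(T))\,dT .
\end{align*}
In the second identity, the beads of the two surfaces are the pockets on the two sides of the loop.
\end{itemize}

\subsection{Outline of proofs}\label{sub-outline}

Section~\ref{sec-chain} computes the Laplace transform of a generalized disk with marked beads. Section~\ref{sec-weld} inserts the result into (Q3) and obtains every moment we need that involves a single loop. Section~\ref{sec-conclusion} subtracts these moments from (C4) and proves Theorem~\ref{thm-cle}. In Section~\ref{sec-perc}, a coupling shows that a marked site of a lattice block can be replaced by a small hole.

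\section{Marked beads are linked by Poissonian chains}\label{sec-chain}

Here we prove Lemma~\ref{lem-beads}, which gives one factor for each marked bead, and Lemma~\ref{lem-pair}, which pairs two generalized disks. We use the variables
\[
y=\cosh u,\qquad t=\psi(y):=\cosh(pu),\qquad\text{so that}\qquad\psi'(y)=\frac{p\sinh(pu)}{\sinh u}.
\]
We also use the classical formulas
\begin{gather}
K_\nu(x)=\int_0^\infty e^{-x\cosh u}\cosh(\nu u)\,du=\frac x\nu\int_0^\infty e^{-x\cosh u}\sinh(\nu u)\sinh(u)\,du,\label{eq-K}\\
\int_0^\infty e^{-x\cosh u}K_\nu(x)\,dx=\frac{\pi\sinh(\nu u)}{\sin(\pi\nu)\sinh u},\qquad|\nu|<1.\label{eq-KL}
\end{gather}

\begin{lemma}[Marked beads]\label{lem-beads}
Let $n\ge0$, let $w_1,\dots,w_n$ be nonnegative measurable functions on $(0,\infty)$, and set $\varphi_i(y)=\QD[\ell\,w_i(\ell)e^{-y\ell-\mu A}]$. Then
\begin{equation}\label{eq-beads}
\bN\Big[T^{1-n}e^{-tT-\mu A}\sum\prod_{i=1}^nw_i(\ell_i)\Big]=\frac{\varphi_1(y)\cdots\varphi_n(y)}{\psi'(y)} .
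\end{equation}
The sum is over $n$-tuples of distinct beads, and $\ell_1,\dots,\ell_n$ are their boundary lengths.
\end{lemma}

\begin{proof}
Let $G$ take values in $[0,1]$, with $1-G(\ell)=O(\ell^2)$. Set
\[
\psi_G(y)=\int\big(G(\ell)e^{-y\ell}-1+y\ell\big)\,\Pi(d\ell).
\]
Suppose $y>0$ and $\psi_G(y)=t>0$. The process $e^{-yY_s-ts}\prod_{s'\le s}G(\Delta Y_{s'})$ is a martingale, bounded until $Y$ hits $-1$. Optional stopping and the exponential formula for excursions give
\begin{equation}\label{eq-root}
\bN\Big[1-e^{-tT}\prod_{\text{beads}}G(\ell)\Big]=y .
\end{equation}

We claim that $\psi_{G_1}=\psi$. The $y$-derivative of \eqref{eq-KL} extends analytically to $|\nu|<2$, and at $\nu=p$ it gives $\psi_{G_1}''=\psi''$. Both functions equal $2^{p-1}y^p+o(1)$ as $y\to\infty$, which proves the claim. Differentiating \eqref{eq-root} in $t$ now gives the case $n=0$.

For $n\ge1$, monotone convergence lets us assume that each $w_i$ is bounded with compact support in $(0,\infty)$. Take $G=G_1\cdot(1-\sum_i\eps_iw_i)$ with small $\eps_i\geq0$, so that $\psi_G=\psi-\sum_i\eps_i\varphi_i$. By Lagrange inversion, the coefficient of $\eps_1\cdots\eps_n$ in the root of $\psi_G=t$ is $\partial_t^{n-1}(\varphi_1\cdots\varphi_n/\psi')$. Comparing with the left side of \eqref{eq-root} gives
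\[
\bN\Big[e^{-tT-\mu A}\sum\prod_iw_i(\ell_i)\Big]=(-\partial_t)^{n-1}\frac{\varphi_1\cdots\varphi_n}{\psi'} .
\]
Integrate $n-1$ times from $t$ to $\infty$. There are no boundary terms, since the $\varphi_i$ and their derivatives decay exponentially in $y$.
\end{proof}

The factor $1/\psi'$ has a geometric meaning. We have $\psi'(y)=\QD[\ell^2(1-e^{-y\ell-\mu A})]$, and $\ell^2\,\QD$ is the measure on weight $2$ quantum disks. So $1/\psi'=\int_0^\infty e^{-s\psi'}ds$ is the Laplace transform of a Poissonian chain of weight $2$ disks whose duration is sampled from Lebesgue measure. Up to a constant, this chain is the thin quantum disk of weight $\gamma^2-2$ defined in \cite{AHS}.

By (Q2) and \eqref{eq-KL}, a bead sampled from $\mathcal M_\nu$ contributes the factor
\begin{equation}\label{eq-phi}
\mathcal M_\nu[\ell e^{-y\ell-\mu A}]=k(\nu)\frac{\sinh(\nu u)}{\sinh u},\qquad k(\nu):=\frac{\pi c(\nu)}{\sin(\pi\nu)} .
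\end{equation}
We also need two area-typical points that may or may not share a bead.

\begin{lemma}\label{lem-two}
We have $\displaystyle\GQD[A^2e^{-tT-\mu A}]=k(\nu_0)^2\frac{\sinh u}{p\sinh(pu)}$.
\end{lemma}

\begin{proof}
By scaling, \eqref{eq-root} for $G_M$ reads $\bN[1-e^{-tT-\mu M^2A}]=M\cosh u$, where now $t=M^p\cosh(pu)$. At fixed $t$ we have $\partial_Mu=-\coth(pu)/M$. Applying $(2\mu M)^{-1}\partial_M$ gives
\[
\bN[Ae^{-tT-\mu M^2A}]=\frac{\sinh(\nu_0u)}{2\mu M\sinh(pu)}=\partial_t\,\frac{pM^{\nu_0}\cosh(\nu_0u)}{2\mu\nu_0} .
\]
Comparing with \eqref{eq-beads} for $n=1$ shows that $k(\nu_0)=p/(2\mu)$. Applying $-(2\mu M)^{-1}\partial_M$ at $M=1$ gives
\[
\bN[A^2e^{-tT-\mu A}]=-\partial_t\,\frac{p\sinh u}{4\mu^2\sinh(pu)} .
\]
Now integrate from $t$ to $\infty$.
\end{proof}

For a function $f\ge0$ on $(0,\infty)$, write $\hat f(u)=\int_0^\infty e^{-T\cosh(pu)}f(T)\,dT$.

\begin{lemma}[Pairing]\label{lem-pair}
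Let $0<\nu\le1$, and let $f_\nu$ satisfy $\hat f_\nu(u)=\frac{\sinh(\nu u)}{p\sinh(pu)}$. For every $f\ge0$,
\begin{align}
\int_0^\infty f_\nu(T)f(T)\,dT&=\frac{\sin(\pi\nu/p)}\pi\int_0^\infty\cosh(\nu u)\hat f(u)\,du,\label{eq-pair1}\\
\int_0^\infty f_\nu(T)f(T)\,\frac{dT}T&=\frac{p\sin(\pi\nu/p)}{\pi\nu}\int_0^\infty\sinh(\nu u)\sinh(pu)\hat f(u)\,du.\label{eq-pair2}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{eq-KL}, $f_\nu=\frac{\sin(\pi\nu/p)}{\pi p}K_{\nu/p}$. Insert the two representations \eqref{eq-K} of $K_{\nu/p}$, with $pu$ as the variable of integration, and use Tonelli's theorem.
\end{proof}

Note that $\hat f_1=1/\psi'$ is the transform \eqref{eq-beads} with no marked bead, and $k(\nu)\hat f_\nu$ is the transform with one bead from $\mathcal M_\nu$.

\section{Welding along one loop yields explicit moments}\label{sec-weld}

In this section $|z_i-z_j|=1$ for $i\ne j$, and $\nu_i\in(0,\nu_0]$. Then $\lambda_i\ge0$ and $\gamma\le\alpha_i<Q$. Since $\gamma^2>2$, we also have $\bar\alpha>2Q$, so (Q1) applies.

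We first put general insertions into (Q3), using the reweighting method of \cite{AHSint,ARS}. An \emph{arrangement} specifies the side of the loop on which each $z_i$ lies. It also specifies either that the three points are in different pockets, or that only $z_1$ and $z_2$ share a pocket. In the latter case we allow a weight $b\geq0$, which is a measurable function of their hyperbolic distance in that pocket. In the former case $b=1$.

\begin{lemma}\label{lem-reweight}
There is a constant $c_0\in(0,\infty)$, depending only on $\kappa$, such that for every arrangement
\begin{equation}\label{eq-weld}
D\cdot\E\Big[\sum_\eta b\prod_{i=1}^3r_i(\eta)^{\lambda_i}\Big]=c_0\int_0^\infty T^{n-3}f^{\rm b}(T)f^{\rm w}(T)\,dT .
\end{equation}
The sum is over the CLE loops with this arrangement, and $n\in\{2,3\}$ is the number of pockets containing a marked point. The transforms $\hat f^{\rm b}$ and $\hat f^{\rm w}$ are given by \eqref{eq-beads}, with one factor for each marked pocket on the black and white side, respectively.

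A pocket containing only $z_i$ has the factor \eqref{eq-phi} with $\nu=\nu_i$. A pocket containing $z_1$ and $z_2$ has the factor $\int\ell e^{-y\ell}Z(d\ell)$, for a measure $Z$ that depends only on $\nu_1,\nu_2$ and $b$. With the same $Z$, and a constant $c_1\in(0,\infty)$ depending only on $\kappa$,
\begin{equation}\label{eq-weld-simple}
D\int b\prod_{i=1}^3r_i(\eta)^{\lambda_i}\,\SLE^{\rm loop}_{16/\kappa}(d\eta)=c_1\,c(\nu_3)\int K_{\nu_3}(\ell)\,Z(d\ell),
\end{equation}
where the integral is over simple loops separating $z_3$ from $z_1$ and $z_2$.
\end{lemma}

\begin{proof}
Mark three area-typical points on both sides of the second identity in (Q3), and restrict to the arrangement. By (Q1) and (C3), the left side becomes a multiple of the product of $\LF_{\mathbb C}^{(\gamma,z_i)_i}$ and the loop intensity measure. On the right, each marked bead is weighted by its area, once for each point it carries.

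Let $\chi_i$ map $\D$ conformally onto the pocket of $z_i$, with $\chi_i(0)=z_i$. Let $\theta_i$ be the image under $\chi_i$ of the uniform probability measure on $\partial B_\eps(0)$. Restrict to the event that the sets $\chi_i(\overline{B_\eps(0)})$ are disjoint. Writing $\phi$ for the field, weight both sides by
\[
\prod_{i=1}^3\eps^{(\alpha_i^2-\gamma^2)/2}\exp\Big((\alpha_i-\gamma)\big[(\phi,\theta_i)+Q\log r_i(\eta)\big]\Big).
\]
The square bracket is a circle average of $\phi\circ\chi_i+Q\log|\chi_i'|$. So the weight is a function of the marked beads.

On the sphere, $\theta_i$ is harmonic measure from $z_i$. Its potential agrees with that of a point mass at $z_i$ outside $\chi_i(B_\eps(0))$, and its logarithmic energy is $-\log(\eps r_i(\eta))$. By Girsanov's theorem, the field outside these three sets now has the law $\LF_{\mathbb C}^{(\alpha_i,z_i)_i}$. The loop acquires the weight
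\[
\prod_ir_i(\eta)^{Q(\alpha_i-\gamma)-(\alpha_i^2-\gamma^2)/2}=\prod_ir_i(\eta)^{\lambda_i}.
\]
The same calculation in $\D$ changes the measure of a bead with one point from $\mathcal M_{\nu_0}$ to $\mathcal M_{\nu_i}$. It changes the measure of a bead with two points to a mixture over $x\in(0,1)$ of the fields $\LF_\D^{(\alpha_1,0),(\alpha_2,x)}$. Let $Z$ be the law of the boundary length under this mixture, weighted by $be^{-\mu A}$.

These identities are consistent as $\eps\downarrow0$, so they hold for the whole field. Integrate $be^{-\mu A}$. Area is additive under welding. By Lemma~\ref{lem-beads}, a side with $j$ marked beads has mass $T^{j-2}f(T)\,dT$, where $\hat f$ is given by \eqref{eq-beads}. Together with the factor $T$ in (Q3), this gives \eqref{eq-weld}. The same weighting applied to the first identity in (Q3) gives \eqref{eq-weld-simple}.
\end{proof}

We now evaluate three sums of the form $\E\sum_\eta\prod_ir_i(\eta)^{\lambda_i}$.
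\begin{itemize}
\item In $X_0$, the three points lie in three different black pockets of $\eta$.
\item In $X_j$, for $j=1,2,3$, the point $z_j$ lies on the white side and the other two lie in different black pockets.
\item In $X_{\rm sep}$, the point $z_3$ lies on the white side and the other two lie anywhere on the black side. Here we take $\nu_1=\nu_2=\nu_0$ and $\nu_3=\nu<\nu_0$.
\end{itemize}

\begin{proposition}[One-loop moments]\label{prop-one-loop}
Let $\Lambda=\Lambda(\nu_1,\nu_2,\nu_3)=c_0\,k(\nu_1)k(\nu_2)k(\nu_3)/(\pi pD)$. Then
\[
X_0=\Lambda\sin\Big(\frac\pi p\Big)I_0,\qquad X_j=\Lambda\sin\Big(\frac{\pi\nu_j}p\Big)I_j,\qquad
X_{\rm sep}=\Lambda\,\frac{\pi}{2p}\,\frac{\sin(\pi/p)\sin(\pi\nu/p)}{\cos(\pi\nu/p)+\cos(\pi/p)} .
\]
\end{proposition}

\begin{proof}
For $X_0$ we have $f^{\rm w}=f_1$ and $\hat f^{\rm b}=\sigma(u)\prod_ik(\nu_i)/(p\sinh u)$. For $X_3$ we have $f^{\rm w}=k(\nu_3)f_{\nu_3}$ and
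\[
\hat f^{\rm b}=k(\nu_1)k(\nu_2)\frac{\sinh(\nu_1u)\sinh(\nu_2u)}{p\sinh(u)\sinh(pu)} .
\]
In both cases, apply \eqref{eq-weld} and \eqref{eq-pair1}.

For $X_{\rm sep}$, add the two arrangements in which $z_1$ and $z_2$ do or do not share a pocket. The black side then has the transform in Lemma~\ref{lem-two}. Apply \eqref{eq-pair1} and the classical integral
\begin{equation}\label{eq-classical}
\int_0^\infty\frac{\cosh(xu)\sinh(x'u)}{\sinh(pu)}\,du=\frac\pi{2p}\,\frac{\sin(\pi x'/p)}{\cos(\pi x/p)+\cos(\pi x'/p)},\qquad|x|+|x'|<p.\qedhere
\end{equation}
\end{proof}

Next we compare a hole with the pockets inside it. Let
\begin{equation}\label{eq-cov}
B(\Omega)=b\cdot\CR(\Omega,z_1)^{\lambda_1}\CR(\Omega,z_2)^{\lambda_2},
\end{equation}
with $b$ as above. Consider the pairs $(\eta,\Omega)$ where $\Omega$ is a black pocket of $\eta$ containing $z_1,z_2$ but not $z_3$. Let $H$ be the complement of $\overline\Omega$. Summing over these pairs, set
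\[
X^{\rm hole}=\E\sum B(\Omega)\,\CR(H,z_3)^{\lambda_3}.
\]
Define $X^{\rm w}$ and $X^{\rm b}$ as $\E\sum B(\Omega)\,r_3(\eta)^{\lambda_3}$, restricted to pairs with $z_3$ on the white and the black side of $\eta$, respectively.

\begin{proposition}[Holes and pockets]\label{prop-hole}
There is $c_2\in(0,\infty)$, depending only on $\kappa$, such that for every $B$ of the form \eqref{eq-cov},
\[
X^{\rm w}=c_2\frac{\sin(\pi\nu_3/p)}{\sin(\pi\nu_3)}X^{\rm hole},\qquad
X^{\rm b}=c_2\frac{\nu_3\sin(\pi/p)}{\sin(\pi\nu_3)}X^{\rm hole}.
\]
\end{proposition}

\begin{proof}
Write $\nu=\nu_3$, $\varphi(y)=\int\ell e^{-y\ell}Z(d\ell)$ and $J=\int K_\nu\,dZ\in[0,\infty]$. By \eqref{eq-K},
\[
\int_0^\infty\sinh(\nu u)\sinh(u)\,\varphi(\cosh u)\,du=\nu J .
\]
For $X^{\rm w}$ we have $f^{\rm w}=k(\nu)f_\nu$ and $\hat f^{\rm b}=\varphi\hat f_1$. For $X^{\rm b}$ we have $f^{\rm w}=f_1$ and $\hat f^{\rm b}=k(\nu)\varphi\hat f_\nu$. So \eqref{eq-weld} and \eqref{eq-pair2} give
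\[
DX^{\rm w}=\frac{c_0}\pi k(\nu)\sin\Big(\frac{\pi\nu}p\Big)J,\qquad
DX^{\rm b}=\frac{c_0}\pi k(\nu)\,\nu\sin\Big(\frac\pi p\Big)J .
\]
By (C3) and color symmetry, the intensity of $\partial\Omega$ is a multiple of $\SLE^{\rm loop}_{16/\kappa}$. So \eqref{eq-weld-simple} shows that $DX^{\rm hole}$ is a constant multiple of $c(\nu)J=k(\nu)\sin(\pi\nu)J/\pi$.
\end{proof}

\section{Conclusion of the proof for CLE}\label{sec-conclusion}

We keep the assumptions of Section~\ref{sec-weld} until the last step. Let $\mathcal K$ be the event that each $z_i$ is on the white side of $\eta_i$. Informally, the three points lie in three holes of a black cluster.

\begin{lemma}[The median]\label{lem-median}
Almost surely there is exactly one object of the following two kinds: a block with $z_1,z_2,z_3$ in different holes, or a loop with $z_1,z_2,z_3$ in different pockets. The event $\mathcal K$ occurs if and only if this object is a black block, or a loop with at least two of the points on its black side. Exchanging the colors exchanges $\mathcal K$ and its complement.

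On $\mathcal K$, let $\zeta_i$ be the loop of the hole $H_i$ in the first case, and the loop itself in the second. If $z_i$ is on the white side of $\zeta_i$, then $\eta_i=\zeta_i$. Otherwise $\eta_i$ is the outermost loop winding around $z_i$ in the pocket of $\zeta_i$ that contains $z_i$.
\end{lemma}

\begin{proof}
Form a graph whose vertices are the loops and the blocks. Each pocket $\Omega$ of a loop $\eta$ gives an edge from $\eta$ to the block of $\Omega$. Deleting this edge disconnects the loops in $\Omega$ from the other loops. By (C1), only finitely many loops split two given loops, so the graph is connected. It is therefore a tree.

A fixed point almost surely lies in a pocket of every loop. It also lies in a hole of every block: inside any pocket it is surrounded by loops, and by local finiteness one of the filled loops containing it is outermost. So each $z_i$ selects an edge at every vertex, and defines an end of the tree. The three ends are distinct, and their median is the unique vertex at which the three selected edges differ. This proves the first claim.

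Any loop separating $z_i$ from the other points lies on the ray from the median to $z_i$. The first loop on this ray is $\zeta_i$. In the cases listed, $\zeta_i$ separates $z_i$ from the other two points exactly when $z_i$ is on its white side. Otherwise the first separating loop is the outermost one winding around $z_i$ in its black pocket, and $z_i$ is on the white side of that loop. So $\mathcal K$ occurs in these cases. The remaining cases are obtained by exchanging colors, and in them each $z_i$ is on the black side of $\eta_i$.
\end{proof}

Set
\[
U=\E\Big[\prod_ir_i(\eta_i)^{\lambda_i};\mathcal K\Big],\qquad W=\E\Big[\prod_ir_i(\eta_i)^{\lambda_i};\Theta\Big],\qquad S_i=S(\nu_i).
\]
All these radii, and the $\rho_i$, are at most $4$ by Koebe's theorem. So $U$, $V$ and $W$ are finite. Lemma~\ref{lem-median}, together with (C1) and (C2), gives
\begin{equation}\label{eq-decomp}
U=W+X_0S_1S_2S_3+X_1S_2S_3+X_2S_1S_3+X_3S_1S_2 .
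\end{equation}
To use this identity we need $U$ in the same normalization as the $X_j$.

\begin{lemma}\label{lem-U}
We have $\displaystyle U=\Lambda\,\frac{\pi\cos^2(\pi/p)}{2p\sin(\pi/p)}\prod_{i=1}^3\tan\frac{\pi\nu_i}p$.
\end{lemma}

\begin{proof}
By color symmetry, $U$ is half the moment in (C4). Hence $U/\Lambda=\prod_i\tilde f(\nu_i)$ for some function $\tilde f$.

Take $\nu_1=\nu_2=\nu_0$ and $\nu_3=\nu<\nu_0$. The loops separating $z_3$ from the other points are $\eta_3$ and the successive loops winding around $z_3$ in its pocket. By (C2) and color symmetry, $X_{\rm sep}=U/(1-S(\nu))$. Proposition~\ref{prop-one-loop} then gives
\[
\tilde f(\nu_0)^2\tilde f(\nu)=\frac\pi{2p}\sin\Big(\frac\pi p\Big)\tan\frac{\pi\nu}p .
\]
This extends to $\nu=\nu_0$ by continuity. Since $\tan(\pi\nu_0/p)=-\tan(\pi/p)$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-cle}]
\textbf{Step 1: removing the pinched configurations.}
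Insert Lemma~\ref{lem-U} and Proposition~\ref{prop-one-loop} into \eqref{eq-decomp}. With $F$ as in \eqref{eq-F}, we get
\begin{equation}\label{eq-W}
W=-\frac{\Lambda}{2\cos(\pi/p)}\,F(\nu_1,\nu_2,\nu_3)\,S_1S_2S_3 .
\end{equation}
When all $\lambda_i=0$, we have $U=\frac12$, and Lemma~\ref{lem-U} determines $\Lambda(\nu_0,\nu_0,\nu_0)$. Thus
\begin{equation}\label{eq-W0}
\P[\Theta]=\frac{p}{2\pi\sin^2(\pi/p)}F(\nu_0,\nu_0,\nu_0).
\end{equation}
This probability is positive. Indeed, it does not depend on the three points, and a black block has infinitely many holes, each of positive area.

\medskip
\noindent\textbf{Step 2: passing to the holes of the block.}
For $i=1,2$, let $R_i$ be either $\rho_i$ or $r_i(\eta_i)$. On $\Theta$, let $\Omega$ be the black pocket complementary to $H_3$. By Lemma~\ref{lem-median}, $R_1$ and $R_2$ are determined by the loops in $\Omega$. For a $\CLE_\kappa$ in a domain $\Omega$ containing $z_1,z_2$, set
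\[
B(\Omega)=\E\big[R_1^{\lambda_1}R_2^{\lambda_2};\ z_1,z_2\text{ lie in different holes of the block of }\Omega\big].
\]
By conformal invariance, $B$ has the form \eqref{eq-cov}. By (C1), (C2) and Lemma~\ref{lem-median},
\[
\E[R_1^{\lambda_1}R_2^{\lambda_2}\rho_3^{\lambda_3};\Theta]=X^{\rm hole},\qquad
\E[R_1^{\lambda_1}R_2^{\lambda_2}r_3(\eta_3)^{\lambda_3};\Theta]=X^{\rm w}+S_3X^{\rm b}.
\]
By Proposition~\ref{prop-hole}, replacing $\rho_3$ by $r_3(\eta_3)$ therefore multiplies the moment by
\begin{equation}\label{eq-r}
c_2\,\frac{\sin(\pi\nu_3/p)+\nu_3\sin(\pi/p)S_3}{\sin(\pi\nu_3)}=-\frac{c_2}{2\cos(\pi/p)}\,\frac{S_3\,\beta(\nu_3)}{\sin(\pi\nu_3)} .
\end{equation}
Do this for each of the three points in turn. Comparing with \eqref{eq-W} gives
\[
V=\mathrm{const}\cdot\Lambda F\prod_{i=1}^3\frac{\sin(\pi\nu_i)}{\beta(\nu_i)}=\mathrm{const}\cdot\frac FC\prod_{i=1}^3L(\nu_i).
\]
In the last equality, the powers of $\mu$ in $c(\nu_i)$ cancel those in $D$. The constant is fixed by \eqref{eq-W0}. This proves \eqref{eq-main} for $\nu_i\in(0,\nu_0]$.

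\medskip
\noindent\textbf{Step 3: negative moments.}
By Lemma~\ref{lem-F}, the right side of \eqref{eq-main} is holomorphic near every point of $(0,\nu_*)^3$. The function $\lambda\mapsto V(\lambda,\lambda,\lambda)$ is the Laplace transform of a positive measure. By Landau's theorem it is singular at its abscissa of convergence, so it is finite for all $\lambda>-\xi$. Since $\rho_i\le4$, it follows that $V$ is finite and holomorphic when all $\mathrm{Re}\,\lambda_i>-\xi$. Analytic continuation completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Equation \eqref{eq-theta} follows from \eqref{eq-W0} and \eqref{eq-F2}. In the ratio in \eqref{eq-Rkappa}, the factors $L$ cancel. If $\nu_*\ne1$, then \eqref{eq-F2} gives $F(\nu_*,\nu_*,\nu_0)=-\beta'(\nu_*)/2\ne0$, and \eqref{eq-Rkappa} follows.
\end{proof}

\section{Application to critical percolation}\label{sec-perc}

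We now take $\kappa=6$ and arbitrary distinct points $z_i$. On $\Theta^\delta$, let $\rho_i^\delta$ be the conformal radius of the hole containing $\hat z_i$, seen from $\hat z_i$. Two lemmas transfer Theorem~\ref{thm-cle} to the lattice.

\begin{lemma}\label{lem-conv}
As $\delta\to0$, the measure $\P[\Theta^\delta,(\rho_i^\delta)_i\in\cdot\,]$ converges weakly to $\P[\Theta,(\rho_i)_i\in\cdot\,]$.
\end{lemma}

\begin{proof}
Each lattice interface is bordered by a closed walk of black sites and a closed walk of white sites. The simple cycles of these walks bound its lattice pockets. The black walk is the boundary of a face of a black cluster. So the complements of the black pockets are exactly the holes of the black blocks, apart from holes that are single triangles. As in Definition~\ref{def-block}, three such holes belong to one block if and only if they are disjoint and no other interface splits two of their interfaces.

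By \cite{CN}, we may couple the interfaces so that they converge almost surely to $\CLE_6$. The boundaries of their macroscopic pockets also converge, by the six-arm argument of \cite{CN}. Indeed, this can fail only if a lattice pocket has a neck of vanishing width between two macroscopic parts. At such a neck, the boundary of the pocket gives four disjoint arms of one color, and the interface gives two arms of the other color. The six-arm exponent is $35/12>2$ \cite{SW}, so the probability that there is such a neck tends to zero.

By the Russo--Seymour--Welsh (RSW) estimates, the probability that $\Theta^\delta$ occurs with some $\rho_i^\delta\le\eps$ tends to zero as $\delta\to0$ and then $\eps\to0$. Outside this event, the three interfaces and any interface splitting two of them are macroscopic. So the criterion above involves only finitely many interfaces and pockets, and it passes to the limit together with the conformal radii.
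\end{proof}

Fix $R>0$ so that the disks $B_{2R}(z_i)$ are disjoint. Recolor all sites outside $B_R(z_i^\delta)$ black, and consider the resulting infinite block. Let $\mathcal A_i(0)$ be the event that it contains $z_i^\delta$. For $\eps>0$, let $\mathcal A_i(\eps)$ be the event that its hole containing $\hat z_i$ has conformal radius at most $\eps$.

These events are increasing, and they are independent for different $i$. Their probability $q^\delta(\eps)$ does not depend on $i$. For $J\subset\{1,2,3\}$ with $|J|\ge2$, set
\[
G_J^\delta=P^\delta\big((z_i)_{i\in J}\big)\big/q^\delta(0)^{|J|}.
\]
The next proof adapts to two disjoint arms the circuit argument of \cite{Kesten,GPS,Camia}.

\begin{lemma}[Sites and small holes]\label{lem-couple}
There are constants $c,c'>0$, depending only on $R$ and the $z_i$, with the following property. For $|J|\ge2$, $10\delta<\eps<R/4$ and $\eps_i\in(0,\eps]$, we have $c\le G_J^\delta\le1$ and
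\[
\Big|\P[\Theta^\delta,\ \rho_i^\delta\le\eps_i\ \forall i\in J]-G_J^\delta\prod_{i\in J}q^\delta(\eps_i)\Big|\le c'\eps^c\prod_{i\in J}q^\delta(\eps_i).
\]
For every $J$, the probability on the left is at most $\prod_{i\in J}q^\delta(\eps_i)$.
\end{lemma}

\begin{proof}
Let $\mathcal E$ be the event in the display, and let $\mathcal E'$ be the event that the sites $z_i^\delta$, $i\in J$, lie in one black block. Then
\[
\mathcal E\subset\mathcal A:=\bigcap_{i\in J}\mathcal A_i(\eps_i),\qquad \mathcal E'\subset\mathcal A':=\bigcap_{i\in J}\mathcal A_i(0).
\]
This gives the upper bounds, and shows that $G_J^\delta=\P[\mathcal E'\mid\mathcal A']$.

A block with sites on both sides of a black circuit meets the circuit at least twice, and hence contains it. Conversely, the block of a black circuit consists of the circuit and the sites joined to two different sites of it by otherwise disjoint black paths. So its part inside the circuit depends only on the inside, and its part outside depends only on the outside.

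By RSW, with probability bounded below there are black circuits around each $z_i^\delta$ in $B_R(z_i^\delta)\setminus B_{R/2}(z_i^\delta)$ which all lie in one block. Together with $\mathcal A'$, this increasing event implies $\mathcal E'$. Harris' inequality gives $G_J^\delta\ge c$.

We now couple configurations $\omega_0,\omega,\omega'$ with laws $\P$, $\P[\cdot\mid\mathcal A]$ and $\P[\cdot\mid\mathcal A']$. Reveal the sites one at a time, using the same uniform variable in all three. By Harris' inequality, a revealed site that is black in $\omega_0$ is black in $\omega$ and $\omega'$.

For each $i\in J$, explore outwards to the innermost black circuit of $\omega_0$ around $B_{2\eps}(z_i^\delta)$, and reveal everything inside it. No site outside this circuit is revealed. By RSW, with probability at least $1-c'\eps^c$ these circuits lie in the disks $B_R(z_i^\delta)$.

In that case, $\mathcal A$ and $\mathcal A'$ impose the same condition on the unrevealed sites: each circuit has two disjoint black arms leaving its disk. So we may take $\omega=\omega'$ outside the circuits. Then each of $\omega\in\mathcal E$ and $\omega'\in\mathcal E'$ is equivalent to the circuits lying in one block. Hence $|\P[\mathcal E\mid\mathcal A]-\P[\mathcal E'\mid\mathcal A']|\le c'\eps^c$.
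\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-perc}]
The limit of $\P[\Theta^\delta]$ follows from Lemma~\ref{lem-conv} and \eqref{eq-theta} with $p=3/2$.

The ratio in \eqref{eq-ratio} equals $G^\delta_{123}/(G^\delta_{12}G^\delta_{23}G^\delta_{13})^{1/2}$. Take any sequence $\delta\to0$. Pass to a subsequence along which $G_J^\delta\to G_J\in[c,1]$ and the monotone functions $q^\delta$ converge pointwise to some $q$. By Lemma~\ref{lem-conv}, the estimates of Lemma~\ref{lem-couple} hold for $\Theta,\rho_i,G_J,q$, for almost all $(\eps_i)$.

Fix a small $\eps$. For $\lambda\in(-\xi,0)$, let $\Psi(\lambda)=|\lambda|\int_0^\eps q(x)x^{\lambda-1}dx$. Write
\[
\rho_i^\lambda=|\lambda|\int_0^\eps1_{\rho_i\le x}\,x^{\lambda-1}dx+\max(\rho_i,\eps)^\lambda,
\]
where the last term is at most $\eps^{-\xi}$. Expanding the product over $i\in J$ gives
\begin{equation}\label{eq-abel}
\E\Big[\prod_{i\in J}\rho_i^\lambda;\Theta\Big]=\big(G_J+O(\eps^c)\big)\Psi(\lambda)^{|J|}+O_\eps\big(1+\Psi(\lambda)^{|J|-1}\big),
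\end{equation}
and the last error term is nonnegative.

By Theorem~\ref{thm-cle}, $V(\lambda,\lambda,0)$ is finite for $\lambda>-\xi$. It diverges as $\lambda\downarrow-\xi$, because $L$ has a pole at $\nu_*$, while $F/C$ is nonzero at $(\nu_*,\nu_*,\nu_0)$ by \eqref{eq-F2} and \eqref{eq-zeros}. So $\Psi(\lambda)$ is finite and tends to infinity as $\lambda\downarrow-\xi$.

Let $\lambda\downarrow-\xi$ and then $\eps\to0$ in \eqref{eq-abel}. The powers of $|z_i-z_j|$ in \eqref{eq-V} cancel, and we obtain
\[
\frac{G_{123}^2}{G_{12}G_{23}G_{13}}=\lim_{\lambda\downarrow-\xi}\frac{V(\lambda,\lambda,\lambda)^2}{V(\lambda,\lambda,0)^3} .
\]
The right side does not depend on the subsequence, so the limit \eqref{eq-ratio} exists. Corollary~\ref{cor} and Lemma~\ref{lem-closed} identify it with \eqref{eq-Rbb}.
\end{proof}

\appendix
\section{Special function computations}\label{app}

\begin{lemma}\label{lem-F}
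The function
\[
F(\nu_1,\nu_2,\nu_3)\prod_{\pm,\pm}\Upsilon\Big(\frac Q2+\frac\gamma4(\nu_1\pm\nu_2\pm\nu_3)\Big)\prod_{i=1}^3\frac1{\nu_i-1}
\]
extends to an entire function on $\mathbb C^3$. Moreover,
\begin{equation}\label{eq-F2}
F(\nu,\nu,\nu_0)=\tfrac12\big(\pi\cot(\pi\nu)\beta(\nu)-\beta'(\nu)\big).
\end{equation}
\end{lemma}

\begin{proof}
The parts of $I_0,\dots,I_3$ coming from $u\le1$ are entire. For $u\ge1$, expand the integrands in powers of $e^{-2u}$ and $e^{-2pu}$. Each integral becomes a sum of functions of one variable $x=\nu_1\pm\nu_2\pm\nu_3$, with at most simple poles at the points \eqref{eq-zeros}. The product of the $\Upsilon$ factors cancels these poles.

When $\nu_3=1$, the terms with $I_0$ and $I_3$ in \eqref{eq-F} cancel. For small $\nu_1,\nu_2$, formula \eqref{eq-classical} gives
\[
\sin\Big(\frac{2\pi\nu_1}p\Big)I_1+\sin\Big(\frac{2\pi\nu_2}p\Big)I_2=\frac\pi p\sin\frac{\pi\nu_1}p\sin\frac{\pi\nu_2}p .
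\]
This cancels the first term of \eqref{eq-F}. So $F(\nu_1,\nu_2,1)=0$, and symmetry gives the first claim.

Now let $\nu_1=\nu_2=\nu\in(0,1)$ and $\nu_3=p-1$. The addition formulas for $\sinh$ give
\begin{align*}
I_0+I_3&=\int_0^\infty\frac{\sinh^2(\nu u)}{\sinh^2u}\,du=\frac{1-\pi\nu\cot(\pi\nu)}2,\\
I_1+I_2&=\int_0^\infty\sinh(2\nu u)\big(\coth u-\coth(pu)\big)\,du=\frac\pi{2p}\cot\frac{\pi\nu}p-\frac\pi2\cot(\pi\nu).
\end{align*}
Substituting these into \eqref{eq-F}, and using $\sin(2\pi\nu_0/p)=-\sin(2\pi/p)$, gives \eqref{eq-F2}.
\end{proof}

\begin{lemma}\label{lem-closed}
For $\kappa=6$, the right side of \eqref{eq-Rkappa} is the square of \eqref{eq-Rbb}.
\end{lemma}

\begin{proof}
Here $p=3/2$. For $|x|<5$, define
\[
E_1(x)=\frac12\int\frac{e^{xv}\,dv}{\sinh(2v)\sinh(3v)},\qquad E_2(x)=\frac12\int\frac{e^{xv}\cosh(2v)\,dv}{\sinh^2(2v)\sinh(3v)},
\]
where each integral is averaged over the two contours $\mathbb R\pm i0$. The shift $v\mapsto v+i\pi$ multiplies each integrand by $-e^{i\pi x}$. Summing the residues at $i\pi/3$, $i\pi/2$, $2i\pi/3$, and half the residues at $0$ and $i\pi$, gives
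\begin{align*}
E_1(x)&=\frac{\pi}{2\cos\frac{\pi x}2}\Big(\frac12+\frac x6\sin\frac{\pi x}2-\frac4{3\sqrt3}\cos\frac{\pi x}6\Big),\\
E_2(x)&=\frac{\pi}{2\cos\frac{\pi x}2}\Big(\frac x4+\frac{3x^2-5}{72}\sin\frac{\pi x}2-\frac49\sin\frac{\pi x}6\Big).
\end{align*}
In particular $xE_1(x)-2E_2(x)=\frac\pi{72}g(x)$.

Substitute $u=2v$ in \eqref{eq-F} and continue analytically to $\nu_i=\nu_*=a/2$. This gives
\begin{align*}
F(\nu_*,\nu_*,\nu_*)&=\frac{4\pi}{3\sqrt3}\sin^3\frac{\pi a}3-\frac32\sin\Big(\frac{2\pi a}3\Big)\big(E_1(3a)-E_1(a)\big)-\frac{\sqrt3}4\big(E_2(3a)-3E_2(a)\big)\\
&=\frac{\sqrt3\,\pi}{576}\Big(256\sin^3\frac{\pi a}3+g(3a)-3g(a)\Big),
\end{align*}
where the second equality uses \eqref{eq-a}.

By Hadamard's theorem, $\Upsilon(\frac Q2+\frac\gamma8x)$ is the exponential of an even quadratic polynomial times $\prod(1-x^2/N^2)e^{x^2/N^2}$, with $N=5+4m+6n$. The exponential factors cancel in the following ratio, and \eqref{eq-dozz} gives
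\[
\frac{C(\nu_*,\nu_*,\nu_0)^3}{C(\nu_0,\nu_0,\nu_0)\,C(\nu_*,\nu_*,\nu_*)^2}=\prod_{m,n\ge0}h(5+4m+6n).
\]
Only the factor $h(5)$ is negative. Finally, $16\pi\sin^2(\pi/p)/p=8\pi$ and $\beta'(\nu_*)=2\big(\frac{2\pi}3\cos\frac{2\pi a}3+\frac{\sqrt3}4\big)$. Substituting into \eqref{eq-Rkappa} proves the lemma.
\end{proof}

\end{document}
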